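\documentclass[letterpaper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}
\usepackage[left=3cm,right=3cm,bottom=3.2cm]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}

\def\e{\epsilon}
\def\PB{{\mathsf P}}
\def\PK{{\mathbb P}^1(K)}
\def\HH{{\mathbb H}}
\def\M{{\mathcal M}}
\def\T{{\mathcal T}}
\def\cP{{\mathcal P}}
\def\cB{{\mathcal B}}
\def\E{{\mathbf E}}
\def\Prob{{\mathbf P}}
\def\htop{h_{top}}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Entropy at infinity for non-archimedean rational maps]{Entropy at infinity and measures of maximal entropy for non-archimedean rational maps}
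\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study rational maps acting on the Berkovich projective line over a non-archimedean field of characteristic zero, allowing wild ramification. We prove that every such map with a classical repelling periodic point has a unique measure of maximal entropy. The proof treats the classical points as the points at infinity of the hyperbolic space, and bounds the entropy that is lost when mass escapes to them. The measure of maximal entropy lives on the hyperbolic space exactly when the entropy at infinity is smaller than the topological entropy. We also prove Rokhlin's entropy formula for all invariant measures of all rational maps, which answers a question of Favre and Rivera-Letelier.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A rational map of degree $d\ge2$ on the Riemann sphere has topological entropy $\log d$. Lyubich \cite{ly} and Freire-Lopes-Ma\~n\'e \cite{flm,ma} proved that it has a unique measure of maximal entropy, which is the limit distribution of the preimages of any non-exceptional point.

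Over a non-archimedean field $K$, a rational map $f$ acts on the Berkovich projective line. This is a compact tree, formed by the classical points $\PK$ and by a metric tree $\HH$ called the hyperbolic space. Favre and Rivera-Letelier \cite{fr1} showed that preimages still equidistribute to a measure $\rho$, the equilibrium measure. They also showed that the topological entropy can be smaller than $\log d$, and that $\rho$ may fail to maximize the entropy. Thus the equilibrium measure does not decide whether a measure of maximal entropy exists, or whether it is unique.

More recently, the same authors \cite{fr2} settled both questions for tame maps, and observed that Lyubich's method applies whenever $\rho(\PK)=1$. This leaves out the maps for which $\rho$ has negative Lyapunov exponent, or equivalently, for which $\rho$ charges the locus of inseparable ramification. Such maps occur in positive residue characteristic, for instance over $\mathbb C_p$, and they need not be locally injective on their Julia sets. The entropy of some wild examples was computed with countable Markov shifts in \cite{fr1,bbc}; for other results on the topological entropy see \cite{ftx,hnw}. We know of no general existence or uniqueness result in this regime.

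In a different setting, Iommi-Todd-Velozo \cite{itv} and Velozo \cite{ve} studied the entropy and the pressure at infinity of countable Markov shifts. The main idea of \cite{ve} is to split the limit of a sequence of invariant measures into a part that stays and a part that escapes, and to bound the contribution of the second by a pressure at infinity, which is computed by penalizing the potential. A gap between the pressure and the pressure at infinity then produces an equilibrium state. We apply this idea to $\HH$, whose boundary at infinity is $\PK$.

\subsection{Statements of the main results}
Let $K$ be an algebraically closed field, complete for a non-trivial non-archimedean absolute value. Let $\PB=\PK\sqcup\HH$ be the Berkovich projective line, and $f\in K(z)$ a map of degree $d\ge2$ with Julia set $J\subseteq\PB$. All measures are Radon. We write $\M(f)$ for the set of invariant probability measures on $J$, and $h(\mu)$ for the entropy of $\mu$. Our first three results assume the following.
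\begin{itemize}
\item[(H)] The field $K$ has characteristic zero and $f$ has a repelling periodic point in $\PK$.
\end{itemize}
Nothing is assumed about the residue characteristic, the ramification or the critical orbits.

\begin{theorem}\label{thm:main}
Assume \emph{(H)}. Then $f:\PB\to\PB$ has a unique measure of maximal entropy $\mu_{max}$. Its support is $J$, and every sequence $(\mu_n)_n$ in $\M(f)$ with $h(\mu_n)\to\htop(f)$ converges weak$^*$ to $\mu_{max}$.
\end{theorem}

\begin{remark}
If $K=\mathbb C_p$ and the coefficients of $f$ are algebraic over $\mathbb Q_p$, then (H) is equivalent to $J\cap\PK\ne\emptyset$, by a theorem of Fan-Nie-Wang \cite{fnw}. We do not settle the problem for wild maps without classical repelling cycles, or in positive characteristic.
\end{remark}

\subsubsection{Entropy at infinity and escape of mass}
We write $(\mu_n)_n\to0$ if $\mu_n(B)\to0$ for every bounded Borel set $B\subseteq\HH$. The entropy at infinity of $f$ is
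$$h_\infty(f)=\sup_{(\mu_n)_n\to0}\limsup_{n\to\infty}h(\mu_n),$$
where the sequences are taken in $\M(f)$. Entropy can also be lost without escape of mass, because distinct preimages can merge at a ramified point of $\HH$. To account for this, if $\mu(\HH)=1$ we set
$$\widetilde h(\mu)=h(\mu)+\int\log\frac{\deg_f(x)}{k(x)}\,d\mu(x).$$
Here $\deg_f$ is the local degree and $k\le\deg_f$ is the inseparable degree, defined in subsection \ref{sub:radii}.

\begin{theorem}\label{thm:usc}
Assume \emph{(H)} and let $(\mu_n)_n$ be a sequence in $\M(f)$. Along a subsequence it converges weak$^*$ to $\alpha\mu+(1-\alpha)\nu$, where $\mu,\nu\in\M(f)$, $\mu(\HH)=1$, the number $\alpha$ is the supremum of $\liminf_n\mu_n(B)$ over bounded sets $B\subseteq\HH$, and
$$\limsup_{n\to\infty}h(\mu_n)\le\alpha\,\widetilde h(\mu)+(1-\alpha)h_\infty(f).$$
Moreover, $h_\infty(f)=h(\nu_\infty)$ for an ergodic measure $\nu_\infty\in\M(f)$ carried by $\PK$.
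\end{theorem}

Terms with coefficient zero are to be omitted. The gap at infinity determines where the measure of maximal entropy lives.

\begin{theorem}\label{thm:gap}
Assume \emph{(H)}. Then:
\begin{enumerate}
\item If $h_\infty(f)<\htop(f)$, then $\mu_{max}(\HH)=1$.
\item If $h_\infty(f)=\htop(f)$, then $\mu_{max}=\nu_\infty$, and so $\mu_{max}(\PK)=1$.
\end{enumerate}
\end{theorem}

The second case occurs when $\rho(\PK)=1$. The first occurs in Example \ref{ex}.

\subsubsection{Two formulas for the entropy}
Let $\mu$ be an invariant probability measure and $y\in f^{-1}(x)$. We denote by $q_\mu(x,y)$ the conditional probability of $y$ given that $f(y)=x$. The next result does not require (H).

\begin{theorem}\label{thm:formulas}
Let $K$ have any characteristic and let $f\in K(z)$ have degree $d\ge2$.
\begin{enumerate}
\item Every invariant probability measure $\mu$ on $\PB$ satisfies
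$$h(\mu)=-\int\log q_\mu(f(y),y)\,d\mu(y).$$
\item If $v$ is an interior point of a segment joining two points of $J$, then
$$\htop(f)=\lim_{n\to\infty}\frac1n\log\#f^{-n}(v).$$
\end{enumerate}
\end{theorem}

For $\mu=\rho$, part (1) reads $h(\rho)=\log d-\int\log\deg_f\,d\rho$. This answers \cite[Question 2]{fr1} affirmatively. Part (2) is an analogue of the Misiurewicz-Szlenk formula for interval maps \cite{msz}.

\subsection{Organization of the article}
\begin{itemize}
\item Section \ref{sec:pre}: We collect facts on the Berkovich line and on backward orbits.
\item Section \ref{sec:ent}: We prove Theorem \ref{thm:formulas} and construct a superharmonic function from the count of preimages.
\item Section \ref{sec:inf}: We study a penalized pressure function and construct $\nu_\infty$.
\item Section \ref{sec:usc}: We prove Theorem \ref{thm:usc}.
\item Section \ref{sec:hyp}: We prove that $\widetilde h\le\htop(f)$, that at most one measure attains equality, and that such a measure has maximal entropy.
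\item Section \ref{sec:mme}: We prove Theorem \ref{thm:main} and Theorem \ref{thm:gap}, and give an example.
\end{itemize}

\section{Preliminaries}\label{sec:pre}
The facts recalled here without proof can be found in \cite{br,be} and \cite[Section 2]{fr1}. The letters $c$ and $C$ denote positive constants which may change from line to line.

\subsection{The Berkovich projective line}\label{sub:berk}
Any two points of $\PB$ are joined by a unique segment $[x,y]$. We say that $y$ is below $x$ if $x\in[y,\infty]$. A finite tree is the convex hull of a finite set. The connected open sets whose boundary is a finite subset of $\HH$ form a basis of the topology. We write $d_\HH$ for the metric of $\HH$ and $\len$ for the associated length. The support of a measure lies in the closure of a countable union of finite trees \cite[Chapter 7]{fj}, so its convex hull is metrizable and has countably many branch points.

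For $R\in K(z)$, let $|R|(x)$ be the absolute value of $R$ at $x$. For $R=z-a$ we write $|x-a|$. The radius $r(x)=\inf_{a\in K}|x-a|$ is upper semi-continuous, and continuous along segments. If $R\ne0$, then $\log|R|$ is piecewise affine on the convex hull of the zeros and poles of $R$, and locally constant elsewhere.

The map $f$ is continuous and open, and it sends finite trees to finite trees. The local degree is upper semi-continuous and multiplicative under composition. The operator $f_*g(x)=\sum_{f(y)=x}\deg_f(y)g(y)$ preserves continuous functions, and $f_*1=d$. If $U$ is open and connected, then $f^{-1}(U)$ has at most $d$ components, and each of them maps onto $U$.

The preimage of a segment $I$ is a finite union of edges. Inside each edge $\deg_f$ is constant and $f$ multiplies lengths by it. At a vertex $y$, the degrees of the edges which lie over a given edge at $f(y)$ add up to $\deg_f(y)$. Hence there are $d$ continuous sections of $f$ over $I$, of which exactly $\deg_f(y)$ pass through each $y\in f^{-1}(I)$. Repeating this on the lifted segments, we obtain sections $\gamma_w:I\to\PB$ of $f^n$, indexed by the words $w\in\{1,\dots,d\}^n$, such that
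\begin{equation}\label{eq:sections}
f\circ\gamma_{wi}=\gamma_w,\qquad \#\{w:y\in\gamma_w(I)\}=\deg_{f^n}(y)\quad\text{for }y\in f^{-n}(I).
\end{equation}

\subsection{The Julia set and its convex hull}\label{sub:julia}
The exceptional points of $f$ are classical Fatou points. For every other point $x$, the measures $d^{-n}(f^n)^*\delta_x$ converge to $\rho$. The measure $\rho$ is mixing, has support $J$, and is the only probability measure with $f^*\rho=d\rho$ that charges no exceptional point \cite[Th\'eor\`eme A]{fr1}. We have $\htop(f)=\htop(f|_J)\le\log d$, and $\htop(f)>0$ unless $J$ is a point \cite[Th\'eor\`emes C and E]{fr1}.

There is a non-repelling fixed point in $\PK$ \cite[Proposition 5.1]{jo}. We choose a coordinate in which it is $\infty$, and in which $\{|z|>1\}$ is mapped into itself. Then $J$ lies in the closed unit disc. On this disc the \emph{depth} $t=-\log r$ is the distance to the Gauss point.

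Suppose that $J$ is not a point. Let $\T$ be its convex hull, and let $\T^\circ$ be the set of points $v$ such that at least two components of $\PB\setminus\{v\}$ meet $J$. Then $\T=J\cup\T^\circ$ is compact, and its classical points form the set $J_K=J\cap K$. Both $\T$ and $\T^\circ$ contain their preimages, because the components of $f^{-1}(U)$ map onto $U$. Equidistribution and compactness give the following.
\begin{itemize}
\item[(C)] If $U$ is an open set which meets $J$, there is $n_0$ such that every point of $\T$ has a preimage of order at most $n_0$ in $U$.
\end{itemize}
In particular, if $J_K$ is non-empty, then it is infinite and dense in $J$.

The Lyapunov exponent of a measure on $\T$ is $\chi(\mu)=\int\log|f'|\,d\mu$. In characteristic zero $\chi(\rho)$ is finite. By \cite[Th\'eor\`eme B]{fr2}, if $\chi(\rho)<0$ then $\rho(\HH)=1$; if $\chi(\rho)>0$ then $\rho(\PK)=1$; and if $\chi(\rho)=0$ and $\rho(\HH)=1$, then $J\subseteq\HH$.

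\subsection{Images of discs}\label{sub:radii}
Define $f^{[j]}\in K(z)$ by $f(z+\zeta)=\sum_jf^{[j]}(z)\zeta^j$, and set
$$\Phi(x,\varrho)=\max_{1\le j\le d}|f^{[j]}|(x)\varrho^j.$$
Let $k(x,\varrho)$ be the least index at which the maximum is attained, and let $k(x)=k(x,r(x))$. Let $\Gamma$ be the convex hull of $\infty$ and of the zeros and poles of the non-zero functions among $f,f^{[1]},\dots,f^{[d]}$. There is $\Lambda>0$ such that
\begin{equation}\label{eq:lip}
|\log\Phi(x,\varrho)-\log\Phi(y,\varrho)|\le\Lambda\len([x,y]\cap\Gamma)\qquad(x,y\in\HH,\ \varrho>0).
\end{equation}
In characteristic zero we also put $W(x,\varrho)=\log\big(\Phi(x,\varrho)/(|f'|(x)\varrho)\big)$ for $0<\varrho\le r(x)$, together with $W(x,0)=0$ and $W(x)=W(x,r(x))$.

\begin{lemma}\label{lem:radii}
If $x\in\HH$, then $r(f(x))=\Phi(x,r(x))$ and $k(x)\le\deg_f(x)$. In characteristic zero the following also hold:
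\begin{enumerate}
\item The function $W$ is non-negative and bounded.
\item There is $C_0>1$ with the following property. If a closed disc of radius $\varrho$ contains no pole and no critical point of $f$, then $f$ is a similarity on each subdisc of radius $\varrho/C_0$. On such a subdisc $\deg_f=1$ and $W=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $x$ be of type II, and choose an open disc of radius $r=r(x)$ below $x$ which misses $\Gamma$. The Taylor coefficients of $f$ at a center of this disc have absolute values $|f^{[j]}|(x)$. The disc is mapped onto an open disc with boundary $f(x)$, with degree at most $\deg_f(x)$. This degree is the least $j\ge1$ which maximizes $|f^{[j]}|(x)r^j$, and the maximum is the radius of the image. This proves the first two claims for $x$. Cauchy's inequality for $f'$ gives $|jf^{[j]}|(x)r^{j-1}\le|f'|(x)$, which bounds $W$. Any other point of $\HH$ is a limit of type II points along a segment, and the claims pass to the limit because $k$ is lower and $\deg_f$ is upper semi-continuous.

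In (2), the Taylor coefficients at any center satisfy $|ja_j|\varrho^{j-1}\le|a_1|$. It suffices to choose $C_0$ with $C_0^{j-1}|j|>1$ for all $j\ge2$.
\end{proof}

\subsection{Backward orbits}\label{sub:back}
Let $\mu$ be an invariant probability measure, and fix a Borel version of $q=q_\mu$. The \emph{backward chain} of $\mu$ is the stationary Markov chain $(x_n)_{n\ge0}$ with kernel $q$ and marginal $\mu$. It satisfies $f(x_{n+1})=x_n$, and it is ergodic if $\mu$ is. We write $q_n$ for its $n$-step kernel. For a function $\phi$ we set $S_n\phi=\sum_{j<n}\phi\circ f^j$, so that $S_n\phi(x_n)=\sum_{j=1}^n\phi(x_j)$.

We use two facts about a probability preserving map $S$. First, if $g$ is measurable and finite, and $g-g\circ S$ is bounded on one side by an integrable function, then $g-g\circ S$ is integrable with integral zero. This follows by truncating $g$, and we call it the coboundary lemma. The second is Atkinson's lemma \cite{at}: if $S$ is ergodic and $\phi$ has integral zero, then almost every point of a set $B$ returns to $B$ at infinitely many times at which the Birkhoff sum of $\phi$ lies in $[-1,1]$.

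\begin{lemma}\label{lem:sep}
Let $\mu$ be a probability measure, $l\ge1$ and $\e>0$. There is a finite set $V^*\subseteq\HH$, disjoint from any prescribed countable set, such that $\mu(f^l(V^*))=0$ and, for all $x$ outside a set of measure less than $\e$, the points of $f^{-l}(x)$ lie in distinct components of $\PB\setminus V^*$.
\end{lemma}
\begin{proof}
Add the preimages of the atoms of $\mu$ to the prescribed set. By Lusin's theorem, $\#f^{-l}(x)$ is continuous on a compact set of measure greater than $1-\e$. For each $x$ in this set, choose finitely many allowed points which separate the preimages of $x$. Since $f^l$ is open, they also separate the preimages of the nearby points of the set. Now take a finite subcover, and discard the null set $f^l(V^*)$.
\end{proof}

\section{Entropy and preimages}\label{sec:ent}
In this section $K$ has any characteristic. For a finite set $V$, we denote by $\cP(V)$ the partition of $\PB\setminus V$ into components, and we set $V_n=\bigcup_{j\le n}f^{-j}(V)$. Note that $\cP(V_n)$ refines $\bigvee_{j\le n}f^{-j}\cP(V)$.

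\subsection{Rokhlin's formula}
\begin{proof}[Proof of Theorem \ref{thm:formulas}(1)]
Let $F$ be the right-hand side and $\mathcal A$ the Borel $\sigma$-algebra. Then $F$ is the supremum of $H(\zeta|f^{-1}\mathcal A)$ over finite partitions $\zeta$, and so $F\le h(\mu)$. For the other inequality we may assume, by the ergodic decomposition, that $\mu$ is ergodic with $h(\mu)>0$. In particular $\mu$ has no atoms.

Call a point ordinary if at most two components of its complement have positive measure. All but countably many points are ordinary. If $V$ consists of ordinary points, then $\cP(V)$ has at most $\#V+1$ elements of positive measure, and an increasing sequence of such partitions generates $\mathcal A$ modulo $\mu$.

Fix $\e>0$. Take $V^*$ from Lemma \ref{lem:sep} with $l=1$, so that $V^*$ and $f(V^*)$ consist of ordinary points, and let $\zeta=\cP(V^*)$. Take a finite set $V\supseteq f(V^*)$ of ordinary points so large that
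$$H(\zeta|f^{-1}\cP(V))\le F+\e\quad\text{and}\quad h(\mu,\cP(V))>\max\{0,h(\mu)-\e\}.$$
Let $\cP_n=\cP(V_n)$, and let $\mathcal R_{n+1}$ be the partition into the components of the sets $f^{-1}(A)$, $A\in\cP_n$.

Suppose that $A\in\cP_n$ contains a point $x$ whose preimages are separated by $V^*$. Each component of $f^{-1}(A)$ misses $V^*$ and contains a preimage of $x$. Hence distinct components lie in distinct elements of $\zeta$. The other elements of $\cP_n$ have total measure less than $\e$, so
$$H(\mathcal R_{n+1}|f^{-1}\cP_n)\le H(\zeta|f^{-1}\cP_n)+\e\log d\le F+\e+\e\log d.$$

Next, $\cP_{n+1}=\mathcal R_{n+1}\vee\cP(V)$, and at most $\#V$ elements of $\mathcal R_{n+1}$ meet $V$. Their measures are at most $\max_{A\in\cP_n}\mu(A)$, which tends to zero by the Shannon-McMillan-Breiman theorem. Thus $H(\cP_{n+1}|\mathcal R_{n+1})\to0$, and
$$h(\mu)-\e\le\limsup_{n\to\infty}\big(H(\cP_{n+1})-H(\cP_n)\big)\le F+\e+\e\log d.$$
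Since $\e$ is arbitrary, $h(\mu)\le F$.
\end{proof}

\begin{remark}\label{rem:fatou}
An ergodic measure on the Fatou set is carried by a cycle of Fatou components. Either these are attracted to a periodic orbit, or $f$ is injective on their union \cite[Proposition 2.16]{fr1}. In both cases the entropy is zero. Thus, if $\htop(f)>0$, every measure of maximal entropy belongs to $\M(f)$.
\end{remark}

Define $\overline h(\mu)=h(\mu)+\int\log\deg_f\,d\mu$. This is an affine function of $\mu$, and we have just shown that
\begin{equation}\label{eq:hbar}
\overline h(\mu)=\int\sum_{f(y)=x}q_\mu(x,y)\log\frac{\deg_f(y)}{q_\mu(x,y)}\,d\mu(x).
\end{equation}

\begin{corollary}\label{cor:hbar}
The function $\overline h$ is upper semi-continuous and bounded above by $\log d$. Among the invariant measures on $\T$, only $\rho$ attains this bound.
\end{corollary}
\begin{proof}
Jensen's inequality in (\ref{eq:hbar}) gives $\overline h(\mu)\le\int\log(f_*g/g)\,d\mu$ for every continuous $g>0$. For $g=1$, equality means that $f^*\mu=d\mu$. This proves the claims about $\log d$.

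For the Borel function $g(y)=\e+q_\mu(f(y),y)/\deg_f(y)$, the integral is at most $\overline h(\mu)+\log(1+d\e)$. Approximate $g$ in $L^1(\mu+f^*\mu)$ by continuous functions with values in $[\e,1+\e]$. This shows that $\overline h(\mu)$ is the infimum of $\int\log(f_*g/g)\,d\mu$ over continuous $g>0$, and each of these integrals is continuous in $\mu$.
\end{proof}

\subsection{Counting preimages}
Assume that $J$ is not a point. Let $N_n(x)=\#f^{-n}(x)$, counted without multiplicity, and $a_n=\min_{\T}N_n$. Since $f^{-1}(\T)\subseteq\T$, we have $a_{n+m}\ge a_na_m$. Therefore $\lambda=\lim a_n^{1/n}$ exists. For an open connected set $U$, let $c_n(U)$ be the number of components of $f^{-n}(U)$.

\begin{lemma}\label{lem:count}
If $U$ and $U'$ are distinct components of $\PB\setminus\{v\}$, then $c_n(U)+c_n(U')>N_n(v)$. If $I\subseteq\T^\circ$ is a compact segment, there is $n_0$ such that $N_n\le2a_{n+n_0}$ on $I$, for every $n$.
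\end{lemma}
\begin{proof}
Join each point of $f^{-n}(v)$ to the components of $f^{-n}(U)$ and $f^{-n}(U')$ which have it on their boundary. This graph has $N_n(v)+c_n(U)+c_n(U')$ vertices and at least $2N_n(v)$ edges. It has no cycles because $\PB$ is a tree, and the first claim follows.

At the two ends of $I$, choose distinct components $U_1,U_2$ of $\PB\setminus I$ which meet $J$, and take $n_0$ from (C) for both. For $v\in I$, let $U\supseteq U_1$ and $U'\supseteq U_2$ be components of $\PB\setminus\{v\}$. We have $N_n\ge c_n(U)$ on $U$, and likewise for $U'$. Hence $a_{n+n_0}\ge\max\{c_n(U),c_n(U')\}\ge N_n(v)/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formulas}(2)]
By Lemma \ref{lem:count}, the limit in the statement is $\log\lambda$. Let $\mathcal G$ be the set of points of $\T^\circ$ which are not in the forward orbit of a branch point of $\T$. Its complement in $\T^\circ$ is countable.

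If $V\subseteq\mathcal G$ is finite, then $\T\setminus V_n$ has $1+\#V_n$ components. So $h(\mu,\cP(V))\le\log\lambda$ for every non-atomic $\mu\in\M(f)$. An increasing sequence of these partitions separates the points of $J$, and the variational principle gives $\htop(f)\le\log\lambda$.

Conversely, fix $v\in\mathcal G$, and take $n_0$ from (C) for the two components of $\PB\setminus\{v\}$ which meet $J$. Given $n$, one of them, say $U$, has $c_n(U)\ge a_n/2$. All but $n_0+1$ components of $f^{-n}(U)$ miss $v,\dots,f^{n_0}(v)$. Each of these has a preimage component of some order $j\le n_0$ which meets $U$ and misses $v$, and so lies in $U$. Hence for some $j$ there are at least $ca_n-1$ components of $f^{-(n+j)}(U)$ inside $U$. They all meet $J$ and $v\in\mathcal G$, so no point lies in the closure of three of them. Their adjacency graph is then a forest, and at least half of them have pairwise disjoint closures. Each closure lies in $\overline U$ and is mapped onto $\overline U$ by $f^{n+j}$. These horseshoes give $\htop(f)\ge\log\lambda$.
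\end{proof}

\begin{corollary}\label{cor:psi}
There is a Borel function $\psi:\T\to[1,\infty]$, bounded on compact segments of $\T^\circ$, such that $\sum_{f(y)=x}\psi(y)\le\lambda\psi(x)$ for all $x\in\T$.
\end{corollary}
\begin{proof}
Take $\lambda_j\downarrow\lambda$ and set $\psi=\liminf_j\big(\sum_n\lambda_j^{-n}N_n\big)/\big(\sum_n\lambda_j^{-n}a_n\big)$. The claims follow from Lemma \ref{lem:count} and from $\sum_{f(y)=x}N_n(y)=N_{n+1}(x)$.
\end{proof}

\section{Pressure at infinity}\label{sec:inf}
From now on we assume (H). At large depth and away from the critical points, preimages do not merge, and a backward step changes the depth by $\log|f'|$. This suggests that $h_\infty(f)$ is the maximum of $\overline h$ subject to $\chi\ge0$, which can be computed by adding a multiple of $\chi$ to $\overline h$. A correction is needed at the points from which backward orbits can leave only through critical points. The same phenomenon was found for complex maps by Makarov and Smirnov \cite{ms}.

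\subsection{The potential}
No critical point in $J_K$ is periodic, so $\deg_{f^n}$ is bounded on $J_K$, uniformly in $n$. For $x\in J_K$, let $\iota(x)$ be the least integer $i$ for which there are infinitely many points $y$ with $f^n(y)=x$ and $\deg_{f^n}(y)\le i$ for some $n$. Then
\begin{equation}\label{eq:iota}
\iota(f(y))\le\deg_f(y)\iota(y).
\end{equation}

Let $m(x)$ be the sum of $\deg_f(a)d^{-j}$ over the critical points $a$ and the integers $j\ge1$ with $f^j(a)=x$. Then $\sum_xm(x)<\infty$. Counted with multiplicity, at most $m(x)d^n$ points of $f^{-n}(x)$ are critical for $f^n$. By equidistribution, if $U$ is open and $m(x)<\rho(U)$, then
\begin{equation}\label{eq:unram}
\lim_{n\to\infty}\#\{y\in U\cap f^{-n}(x):\deg_{f^n}(y)=1\}=\infty.
\end{equation}
Taking $U=\PB$, we see that $\Sigma=\{x\in J_K:\iota(x)>1\}$ is finite. Define
$$u(x)=\sum_{a\in\Sigma}\Big(1-\frac1{\iota(a)}\Big)\log|x-a|,\qquad\tau=t+u,\qquad\varphi=\log|f'|+u-u\circ f.$$
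On $\T\cap\HH$ the corrected depth $\tau$ satisfies $ct-C\le\tau\le t$. By Lemma \ref{lem:radii},
\begin{equation}\label{eq:cocycle}
\tau-\tau\circ f=\varphi+W\quad\text{on }\HH.
\end{equation}

Up to a constant, $\varphi$ is a finite sum $\sum_an_a\log|x-a|$, and we use this expression to define it at classical points. For $a\in J_K$ we have
$$n_a=\frac{\deg_f(a)}{\iota(f(a))}-\frac1{\iota(a)}\ge0.$$
Hence $\varphi:\T\to[-\infty,\infty)$ is continuous. We say that a preimage $y\in f^{-n}(x)$ is \emph{admissible} if $S_n\varphi(y)>-\infty$.

\begin{lemma}\label{lem:adm}
The following hold:
\begin{enumerate}
\item If $U$ is open and meets $J$, there are $n_0$ and $C$ such that every point of $\T$ has a preimage $y\in U$, of some order $1\le n\le n_0$, with $S_n\varphi(y)>-C$.
\item There are $n_1$ and $C$ such that every point of $\T$ has two distinct preimages $y$ of order $n_1$ with $S_{n_1}\varphi(y)>-C$.
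\end{enumerate}
\end{lemma}
\begin{proof}
We first check that each $x\in\T$ has an admissible preimage of positive order in $U$, and two admissible preimages of the same order. If $x\in\HH$, all preimages are admissible, and this follows from equidistribution. Let $x\in J_K$. By the definition of $\iota$, it has a preimage $x'$ of degree at most $\iota(x)$ with $m(x')<\rho(U)$. By (\ref{eq:unram}), for large $n$ there are two points $y\in f^{-n}(x)\cap U$ outside $\Sigma$ with $\deg_{f^n}(y)\le\iota(x)$. Then (\ref{eq:iota}) is an equality along their orbits, which means that they are admissible.

In particular every point has an admissible first preimage, so the common order can be increased at will. Since $f$ is open and $\varphi$ is continuous, compactness makes the constants uniform.
\end{proof}

The next lemma is an analogue of a theorem of Przytycki \cite{pr}; see also \cite{fr2}.

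\begin{lemma}\label{lem:nonneg}
Let $\nu$ be an ergodic measure on $J_K$. Then $\chi(\nu)\ge0$, and $\int\varphi\,d\nu=\chi(\nu)/i$ for some integer $i\ge1$.
\end{lemma}
\begin{proof}
Suppose that $\chi(\nu)<0$, and choose $\e>0$ with $\int\log\max\{|f'|,\e\}\,d\nu<0$. For all small $\varrho$, the disc of radius $\varrho$ about any $x\in J_K$ is mapped into a disc of radius $\varrho\max\{|f'(x)|,\e\}$. Hence a typical point has a neighbourhood whose images all lie in the unit disc. This is impossible for a point of $J$.

If $\nu(\Sigma)=0$, the coboundary lemma gives $\int\varphi\,d\nu=\chi(\nu)$. Otherwise $\nu$ is carried by a cycle, of period $n$ say, on which $\iota$ has a constant value $i$ by (\ref{eq:iota}). Near a point of this cycle $u-u\circ f^n=-(1-1/i)\log|(f^n)'|$, which gives the formula.
\end{proof}

\subsection{The transfer operator}
In this subsection we assume that $\chi(\rho)<0$, so that $J$ meets $\HH$. Fix $s>0$. The operator $L_sg=f_*(e^{s\varphi}g)$ acts on $C(\T)$. We denote its spectral radius by $e^{P(s)}$.

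\begin{lemma}\label{lem:harnack}
The functions $\log L_s^n1$ are Lipschitz on $\T\cap\HH$ for the metric $d_\HH$, uniformly in $n$.
\end{lemma}
\begin{proof}
Write $u=\frac1i\log|Q|$, with $i\ge1$ an integer and $Q$ a polynomial, and set $R=((f^n)')^iQ$. Then $L_s^n1=e^{-su}f^n_*(|R|^{s/i})$. Let $\sigma_j\in K(z)$ be the $j$-th symmetric function of the values of $R$ on the fibers of $f^n$. The poles of $R$ lie in $f^{-n}(\infty)$, and $R/(f^n)^A$ is regular there for $A=2i+\deg Q$. Therefore $\sigma_j$ is a polynomial of degree at most $Aj$, and
$$|\sigma_j|(x)\le e^{Aj\,d_\HH(x,x')}|\sigma_j|(x').$$
List the numbers $\log|R|(y)$, for $y\in f^{-n}(x)$, with multiplicity, and let $b_j(x)$ be the sum of the $j$ largest. By the theory of Newton polygons, $j\mapsto b_j(x)$ is the concave envelope of $j\mapsto\log|\sigma_j|(x)$. Hence $b_j(x)\le b_j(x')+Aj\,d_\HH(x,x')$ for all $j$. This is a weak majorization, so the sums of any increasing convex function over the two lists are ordered in the same way \cite[4.B.2]{moa}. We obtain
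$$f^n_*(|R|^{s/i})(x)\le e^{sA\,d_\HH(x,x')/i}f^n_*(|R|^{s/i})(x').$$
Since $u$ is Lipschitz, the lemma follows.
\end{proof}

Let $\phi=\log\deg_f+s\varphi$. Let $\theta_n$ be the supremum of $e^{S_n\phi}$ over $f^{-n}(\T)$, and $\beta=\lim\frac1n\log\theta_n$. Since $\phi$ is upper semi-continuous, $\beta$ is the maximum of $\int\phi\,d\nu$ over the invariant measures on $\T$. By (H) and Lemma \ref{lem:nonneg}, $\beta>0$. The next argument follows an idea of Inoquio-Renteria and Rivera-Letelier \cite{irr}.

\begin{lemma}\label{lem:key}
We have $\beta<P(s)$.
\end{lemma}
\begin{proof}
For $\xi\in(e^{P(s)},e^{P(s)}+1)$, set $G_\xi=\sum_{n\ge0}\xi^{-n}L_s^n1$. The constants below do not depend on $\xi$. Let $(z_n)_n$ be a backward orbit in $\T$. By Lemma \ref{lem:adm}(2), each $z_n$ has a preimage $z_n'\ne z_{n+n_1}$ of order $n_1$ with $S_{n_1}\varphi(z_n')>-C$. Iterating the inequality $G_\xi\ge\xi^{-n_1}L_s^{n_1}G_\xi$ along each residue class modulo $n_1$, we get
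\begin{equation}\label{eq:exit}
G_\xi(z_0)\ge c\sum_{n\ge0}\xi^{-n}e^{S_n\phi(z_n)}G_\xi(z_n').
\end{equation}
Let $\nu$ be an ergodic measure on $\T$ with $\int\phi\,d\nu=\beta$, and let $(x_n)_n$ be a typical backward orbit. We claim that for some set $B$ of positive measure
\begin{equation}\label{eq:claim}
\sum_{n:\,x_n\in B}\xi^{-n}e^{S_n\phi(x_n)}\le C.
\end{equation}
By Atkinson's lemma we may assume that $x_n\in B$ and $S_n\phi(x_n)\ge n\beta-1$ for infinitely many $n$. Letting $\xi\to e^{P(s)}$, the claim implies that $\beta<P(s)$.

Suppose that $\nu(\HH)=1$, and let $B\subseteq\HH$ be bounded with $\nu(B)>0$. Apply (\ref{eq:exit}) with $z_n=x_n$. The points $z_n'$ with $x_n\in B$ form a bounded set, so $G_\xi(z_n')\ge cG_\xi(x_0)$ by Lemma \ref{lem:harnack}. This proves (\ref{eq:claim}).

Suppose now that $\nu(J_K)=1$, and take $B=J_K$. Then $\deg_f=1$ almost everywhere, and $\chi(\nu)>0$ by Lemma \ref{lem:nonneg}. Both $\log|f'|$ and $\varphi$ are integrable. Hence the distance from $x_n$ to the poles, the critical points and the points with $n_a\ne0$ decays at most subexponentially, while $|(f^n)'(x_n)|$ grows exponentially. By Lemma \ref{lem:radii}(2), a small open disc $D$ about $x_0$ pulls back along $(x_n)_n$ by similarities, to discs on which $\varphi$ is constant. Applying (\ref{eq:exit}) to the pull-backs of each point of $D\cap\T$, we get
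$$\inf_{D\cap\T}G_\xi\ge c\,\min_\T G_\xi\,\sum_{n\ge0}\xi^{-n}e^{S_n\phi(x_n)}.$$
By Lemma \ref{lem:adm}(1), $\min_\T G_\xi\ge c\inf_{D\cap\T}G_\xi$, and (\ref{eq:claim}) follows.
\end{proof}

Let $\cB$ be the space of continuous functions on $\T$ whose total variation $\Var(g)=\int|dg|$ along the tree is finite, with norm $\|g\|_\infty+\Var(g)$. It is dense in $C(\T)$ by the Stone-Weierstrass theorem, and it contains $e^{s\varphi}$ and $\varphi e^{s\varphi}$. We argue as for piecewise monotone interval maps \cite{hk,bk}.

\begin{proposition}\label{prop:rpf}
There is a strictly positive $g_s\in\cB$ with $L_sg_s=e^{P(s)}g_s$. The Markov operator $\Pi_sg=e^{-P(s)}L_s(g_sg)/g_s$ has a unique stationary probability measure $\nu_s$, and:
\begin{enumerate}
\item The measure $\nu_s$ is invariant and ergodic, and its support contains $J$.
\item Every invariant measure $\nu$ on $\T$ satisfies $\overline h(\nu)+s\int\varphi\,d\nu\le P(s)$, with equality if and only if $\nu=\nu_s$.
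\item If $g\in\cB$ and $\int g\,d\nu_s=0$, then $g=\kappa-\Pi_s\kappa$ for some $\kappa\in\cB$.
\end{enumerate}
\end{proposition}
\begin{proof}
By (\ref{eq:sections}), $\Var(f^n_*g)\le\int_{f^{-n}(\T)}\deg_{f^n}|dg|$. The product rule then gives
$$\Var(L_s^ng)\le\theta_n\Var(g)+\int|g|\,dm_n,$$
where $m_n=d^n|de^{sS_n\varphi}|$ is a finite measure on a finite tree. Also, $\|L_s^ng\|_\infty\le|L_s^ng(v)|+\Var(L_s^ng)$ for any fixed $v$. By Helly's theorem, the unit ball of $\cB$ is totally bounded for the seminorm $\int|g|\,dm_n+|L_s^ng(v)|$. By Nussbaum's formula \cite{nu}, the essential spectral radius of $L_s$ on $\cB$ is at most $e^\beta$, which is less than $e^{P(s)}$.

Thus $\xi\mapsto G_\xi\in\cB$ is meromorphic near $e^{P(s)}$. Since $L_s$ is positive on $C(\T)$, we have $\|G_\xi\|_\infty\to\infty$ as $\xi\downarrow e^{P(s)}$. The leading Laurent coefficient is a non-zero eigenfunction $g_s\ge0$. If it vanished at a point, it would vanish at all admissible preimages of that point, and so on $J$ by Lemma \ref{lem:adm}(1). As $J$ meets $\HH$, Lemma \ref{lem:harnack} would give $g_s=0$ on the dense set $\T\cap\HH$. Hence $g_s>0$.

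In the same way, a real continuous function fixed by $\Pi_s$ attains both its maximum and its minimum at every point of $J$, so it is constant. The operator $1-\Pi_s$ is Fredholm of index zero on $\cB$. Its range does not contain $1$, because $\Pi_s$ contracts the uniform norm. Therefore $\cB$ is the direct sum of the constants and this range. This gives (3) and the uniqueness of the stationary measure, which exists by compactness.

The kernel of $\Pi_s$ is $\pi_s(x,y)=\deg_f(y)e^{s\varphi(y)-P(s)}g_s(y)/g_s(x)$, for $y\in f^{-1}(x)$. So $\nu_s$ is invariant, $\varphi\in L^1(\nu_s)$, and the support of $\nu_s$ contains $J$ by Lemma \ref{lem:adm}(1). If $\varphi\in L^1(\nu)$, then (\ref{eq:hbar}) gives
$$\overline h(\nu)+s\int\varphi\,d\nu-P(s)=\int\sum_yq_\nu(x,y)\log\frac{\pi_s(x,y)}{q_\nu(x,y)}\,d\nu(x)\le0,$$
with equality exactly when $\nu$ is stationary. This proves (2), and (2) implies that $\nu_s$ is ergodic.
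\end{proof}

\subsection{The measure at infinity}
\begin{proposition}\label{prop:nuinf}
There is an ergodic measure $\nu_\infty$ on $J_K$, with support $J$, such that every $\nu\in\M(f)$ with $\int\varphi\,d\nu\ge0$ satisfies $\overline h(\nu)\le h(\nu_\infty)$, with equality only if $\nu=\nu_\infty$. More precisely:
\begin{enumerate}
\item If $\chi(\rho)\ge0$, then $\nu_\infty=\rho$ and $h(\nu_\infty)=\log d$.
\item If $\chi(\rho)<0$, then $P$ has a least minimizer $s>0$. For this value, $\nu_\infty=\nu_s$, $\int\varphi\,d\nu_s=0$ and $h(\nu_\infty)=P(s)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Note that $\overline h=h$ for measures on $J_K$. If $\chi(\rho)\ge0$, then $\rho(J_K)=1$ by subsection \ref{sub:julia}, and Corollary \ref{cor:hbar} applies.

Suppose that $\chi(\rho)<0$. By the coboundary lemma, $\int\varphi\,d\rho=\chi(\rho)$. By Proposition \ref{prop:rpf}(2), $P$ is convex and $P(s)\ge\log d+s\chi(\rho)$. By (H), $P(s)\to\infty$ as $s\to\infty$. If $P\ge\log d$ everywhere, then $\int\varphi\,d\nu_s\ge0$ and $\overline h(\nu_s)\to\log d$ as $s\to0$. By Corollary \ref{cor:hbar} we would get $\nu_s\to\rho$ and $\int\varphi\,d\rho\ge0$, which is false. Hence $P$ has a least minimizer $s>0$.

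As $s'\to s$, upper semi-continuity and Proposition \ref{prop:rpf}(2) give $\nu_{s'}\to\nu_s$. Both $\overline h$ and $\nu\mapsto\int\varphi\,d\nu$ are upper semi-continuous and $P(s')\to P(s)$, so $\int\varphi\,d\nu_{s'}\to\int\varphi\,d\nu_s$. Moreover $(s'-s)\int\varphi\,d\nu_{s'}\ge P(s')-P(s)\ge0$. Thus $\int\varphi\,d\nu_s=0$ and $\overline h(\nu_s)=P(s)$.

It remains to show that $\nu_s(J_K)=1$. By Proposition \ref{prop:rpf}(3), $\Pi_s\varphi=\kappa-\Pi_s\kappa$ for some bounded $\kappa$. So, for the chain $(y_n)_n$ with kernel $\pi_s$ and any starting point,
\begin{equation}\label{eq:mart}
S_n\varphi(y_n)+\kappa(y_n)\quad\text{is a martingale.}
\end{equation}
Suppose that $\nu_s(\HH)=1$. By (\ref{eq:cocycle}) and the coboundary lemma, $W=0$ almost everywhere. Given $y_0$, the stationary sequence $(\tau+\kappa)(y_n)$ is then a martingale bounded below. It converges, so it is constant, and by ergodicity $\tau+\kappa$ is constant almost everywhere. Hence $r\ge c$ almost everywhere, and therefore on the support of $\nu_s$. This contradicts $J_K\ne\emptyset$.
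\end{proof}

\section{Upper semi-continuity properties of the entropy map}\label{sec:usc}
A weak$^*$ limit does not record the depth, since classical points can converge to a point of $\HH$. We therefore keep the radius as a second coordinate.

\subsection{Proof of Theorem \ref{thm:usc}}
The set $\widehat J=\{(x,\varrho):x\in J,\ 0\le\varrho\le r(x)\}$ is compact and metrizable, and $\widehat f(x,\varrho)=(f(x),\Phi(x,\varrho))$ is a continuous self-map of it. By Lemma \ref{lem:radii}, the image $\widehat\mu_n$ of $\mu_n$ under $x\mapsto(x,r(x))$ is invariant. Pass to a subsequence along which $\widehat\mu_n\to\widehat\mu$. The sets $\{\varrho>0\}$ and $\{\varrho=0\}$ are invariant. Let $\alpha\mu$ and $(1-\alpha)\nu$ be the projections to $J$ of the restrictions of $\widehat\mu$ to them. Then $\mu(\HH)=1$, and $\alpha$ has the stated value.

We first consider the part that stays. If $\varrho>0$, then
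$$\frac{\Phi(x,\varrho)}{r(f(x))}\le\frac{\varrho}{r(x)},$$
and equality requires $\varrho=r(x)$ or $k(x)=1$. By invariance, equality holds almost everywhere. So $k(x,\varrho)\ge k(x)$ almost everywhere on $\{\varrho>0\}$. The function $k$ is lower semi-continuous on $\widehat J$, and $h(\mu_n)\le\overline h(\mu_n)-\int\log k\,d\widehat\mu_n$. Corollary \ref{cor:hbar} gives
\begin{equation}\label{eq:usc}
\limsup_{n\to\infty}h(\mu_n)\le\alpha\,\widetilde h(\mu)+(1-\alpha)\overline h(\nu).
\end{equation}

We now consider the part that escapes. On $\{\varrho>0\}$, the function $\varphi+W$ is bounded above and is the coboundary of $u(x)-\log\varrho$. Its integral over this set is therefore zero for every invariant measure. Together with Lemma \ref{lem:nonneg}, this gives $\int(\varphi+W)\,d\widehat\mu_n\ge0$. The function $W$ is bounded, and it is continuous except over the critical points in $J_K$. These are not periodic, so they have measure zero. Passing to the limit, we obtain
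$$(1-\alpha)\int\varphi\,d\nu=\int(\varphi+W)\,d\widehat\mu\ge0.$$
If $\alpha<1$, Proposition \ref{prop:nuinf} now shows that
\begin{equation}\label{eq:usc2}
\overline h(\nu)\le h(\nu_\infty),\quad\text{with equality only if }\nu=\nu_\infty.
\end{equation}
The case $\alpha=0$ gives $h_\infty(f)\le h(\nu_\infty)$, and the constant sequence $\mu_n=\nu_\infty$ gives equality. The theorem follows from (\ref{eq:usc}) and (\ref{eq:usc2}).\qed

\section{Measures on the hyperbolic space}\label{sec:hyp}
In this section we prove that a maximizing sequence loses no entropy at the ramified points of $\HH$. This plays the role of the parabolic gap of Dal'Bo-Otal-Peign\'e \cite{dop}. Recall that $\htop(f)=\log\lambda>0$.

\subsection{Shadowing backward orbits by segments}
Throughout this subsection and the next, $\mu$ is an ergodic measure on $J\cap\HH$ with $\widetilde h(\mu)\ge\log\lambda$. Let $(x_n)_n$ be its backward chain, and set
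$$D_n=\deg_{f^n}(x_n),\qquad K_n=\prod_{j=1}^nk(x_j)\le D_n.$$
For all $l,i\ge1$, fix a set $V^*$ as in Lemma \ref{lem:sep} with $\e=1/i$. Let $\mathcal V$ be the union of the corresponding sets $f^l(V^*)$. It is countable and $\mu(\mathcal V)=0$.

Given $x_0$ and a segment $I=[x_0,z]$, possibly reduced to a point, choose sections as in (\ref{eq:sections}). Extend the chain to a random sequence of words $w_n$, by choosing each new letter uniformly among the $\deg_f(x_n)$ letters for which $\gamma_{w_n}(x_0)=x_n$. We write $\gamma_n=\gamma_{w_n}$, and $\Prob$ for the law of this process given $x_0$. The word $w_n$ has probability $\Prob(w_n)=q_n(x_0,x_n)/D_n$. For a measure $\sigma$ on $I$ and a word $w$ of length $n$, set
$$\ell_w=\int\frac{d\sigma(y)}{\deg_{f^n}(\gamma_w(y))}.$$

\begin{lemma}\label{lem:shadow}
For almost every $x_0$ there are a segment $I=[x_0,z]\subseteq\T\cap\HH$, a finite measure $\sigma$ carried by a compact segment of $I\cap\T^\circ$, and $c>0$, such that with positive probability:
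\begin{enumerate}
\item $K_n\ell_{w_n}\ge c$ for every $n$.
\item For each $v\in\mathcal V$, the set $\{n:v\in\gamma_n(I)\}$ has density zero.
\end{enumerate}
\end{lemma}
\begin{proof}
We begin with a distortion estimate. Let $a\in J_K$. Choose $b\in(x_0,a)$ above $a$ with $t(b)\ge t(x_0)$, and $z\in(b,a)$ at a distance $T$ from $b$. Let $\sigma$ be the length on $[b,z]$, so that $\ell_w=\len\gamma_w[b,z]$. Put $o_j=\len(\gamma_j(I)\cap\Gamma)$. We claim that
\begin{equation}\label{eq:dist}
K_n\ell_{w_n}\ge T-2\Lambda\sum_{j=1}^nK_jo_j.
\end{equation}
For $y\in I$, let $\delta_j(y)=t(\gamma_j(y))-t(x_j)$. The function
$$F_j(\delta)=\log r(x_{j-1})-\log\Phi(x_j,r(x_j)e^{-\delta})$$
is increasing, vanishes at zero, and has slope at most $k(x_j)$ on $[0,\infty)$. By (\ref{eq:lip}) and Lemma \ref{lem:radii}, $|\delta_{j-1}(y)-F_j(\delta_j(y))|\le\Lambda o_j$. Hence the numbers $\Delta_j=(\delta_j(z)^+-\delta_j(b)^+)^+$ satisfy $\Delta_{j-1}\le k(x_j)\Delta_j+2\Lambda o_j$. Since $\Delta_0=T$ and $\Delta_n\le\ell_{w_n}$, the claim follows. We now distinguish three cases.

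\medskip
{\bf Case 1} ($\deg_f>k$ on a set of positive measure): Here $\sum_jK_j/D_j<\infty$ almost surely. Let $\Gamma'$ be a finite tree with $m$ ends. Given the orbit $(x_n)_n$, a point $y$ lies on $\gamma_j(I)$ with probability at most $\deg_{f^j}(y)/D_j$. This probability is zero unless $f^j$ maps $[x_j,y]$ injectively into $I$. Integrating over the part of $\Gamma'$ in each of the $m$ segments from $x_j$ to an end, we get
\begin{equation}\label{eq:overlap}
\E\big[\len(\gamma_j(I)\cap\Gamma')\,\big|\,(x_n)_n\big]\le\frac m{D_j}\len(I\cap f^j(\Gamma')).
\end{equation}

Take first $\Gamma'=\Gamma$. Choose $j_0$ such that $\sum_{j>j_0}K_j/D_j\le1/(16\Lambda m)$ with positive probability. As $J_K$ is infinite, we can choose $a$ outside the finite trees $f^j(\Gamma)$, $j\le j_0$. These trees then meet $[x_0,a]$ in sets of finite length. On the event just described, the conditional expectation of $2\Lambda\sum_jK_jo_j$ is at most $C+T/8$, with $C$ independent of $T$. For large $T$, (\ref{eq:dist}) and Markov's inequality give (1) with $c=T/2$ and with positive probability.

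For (2), let $O$ be a connected neighbourhood of $v$ with finite boundary and small measure. If $v\in\gamma_n(I)$ and $x_n\notin O$, then $\gamma_n(I)$ contains a segment from $v$ to $\partial O$. By (\ref{eq:overlap}) for the tree formed by these segments, this has conditional probability at most $C/D_n$, so it happens finitely often. The density in (2) is therefore at most $\mu(O)$, which is arbitrarily small.

\medskip
{\bf Case 2} ($\deg_f=k$ almost everywhere and $\mu(\T^\circ)>0$): By ergodicity $\mu(\T^\circ)=1$. Take $I=\{x_0\}$ and let $\sigma$ be the Dirac mass at $x_0$. Then $\ell_{w_n}=1/D_n=1/K_n$, and (2) is clear.

\medskip
{\bf Case 3} ($\deg_f=k$ almost everywhere and $\mu(\T^\circ)=0$): Here $h(\mu)=\widetilde h(\mu)>0$, so $\mu$ has no atoms. A segment contains at most two points of $J\setminus\T^\circ$, so $\mu$ vanishes on finite trees. Choose a finite set $V$ of ordinary points with $h(\mu,\cP(V))>0$. We have the following property.
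\begin{itemize}
\item[($*$)] For each fixed $y\in\PB$, almost surely there are only finitely many $j$ for which $x_j$ and $y$ lie in the same element of $\bigvee_{i\le j}f^{-i}\cP(V)$.
\end{itemize}
Indeed, by the Shannon-McMillan-Breiman theorem for the backward chain, the element containing $x_j$ eventually has measure at most $e^{-cj}$. The Borel-Cantelli lemma applies to those $j$ for which the element containing $y$ is this small.

Let $\Gamma'$ be a finite tree which contains $\Gamma$, $f(\Gamma)$ and $V$. Choose $j_0$ such that, with positive probability, the coincidence in ($*$) occurs for no $j\ge j_0$ when $y$ is the image of an end of $\Gamma'$. We work on this event. The set $\bigcup_{j\le j_0}f^j(\Gamma')$ is a finite tree containing $\infty$, so the component $B_0$ of its complement which contains $x_0$ is an open disc. Let $B_j$ be the component of $f^{-1}(B_{j-1})$ which contains $x_j$.

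We claim that no $B_j$ meets $\Gamma'$. Otherwise let $j$ be the first index for which this happens, so that $j>j_0$. Since $B_{j-1}$ misses $f(\Gamma)$, no pole of $f$ lies below a point of $B_j$. By the maximum principle and induction, $B_j$ contains everything below each of its points. Therefore it contains an end of $\Gamma'$. The image of this end lies in $B_{j-1}$, and $B_0,\dots,B_{j-1}$ miss $V$. This contradicts the choice of $j_0$.

Now take $a\in J_K\cap B_0$. Then $\gamma_j(I)\subseteq B_j$, so all $o_j$ vanish and (\ref{eq:dist}) gives (1). Part (2) follows from ($*$) with $y=v$.
\end{proof}

\subsection{A lower Gibbs property}
We now compare the backward chain with the function $\psi$ of Corollary \ref{cor:psi}. The last step is the merging argument of Blackwell and Dubins \cite{bd}.

\begin{proposition}\label{prop:gibbs}
We have $\widetilde h(\mu)=\log\lambda$, and there is $c>0$ such that:
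\begin{enumerate}
\item $a_n\ge c\lambda^n$ for infinitely many $n$.
\item For $x$ in a set $E$ of positive measure, $q_l(x,y)\ge c\lambda^{-l}$ for all $l\ge0$ and all $y\in f^{-l}(x)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $x_0$, $I$ and $\sigma$ as in Lemma \ref{lem:shadow}, and let $\Omega$ be the event on which its conclusions hold. For a word $w$ of length $n$, set
$$\Psi_w=\int\frac{\psi(\gamma_w(y))}{\deg_{f^n}(\gamma_w(y))}\,d\sigma(y)\ge\ell_w.$$
By Corollary \ref{cor:psi} and (\ref{eq:sections}), $\Psi_\emptyset<\infty$ and $\sum_i\Psi_{wi}\le\lambda\Psi_w$. Hence
$$M_n=\frac{\Psi_{w_n}}{\lambda^n\Prob(w_n)}=e^{Y_n}K_n\Psi_{w_n},\quad\text{where}\quad Y_n=\log\frac{D_n}{\lambda^nK_n\,q_n(x_0,x_n)},$$
is a non-negative supermartingale. It converges to a finite limit $M_\infty$. On $\Omega$ we have $M_n\ge ce^{Y_n}$, so $g=\sup_{n\ge0}Y_n$ is finite there.

The sequence $Y_n$ is a Birkhoff sum for the shift $S$ of the backward chain. By Theorem \ref{thm:formulas}(1), the mean of $Y_1$ is $\widetilde h(\mu)-\log\lambda\ge0$. By ergodicity $g$ is finite almost surely, and by definition $g-g\circ S\ge Y_1$. The coboundary lemma forces equality. Thus $\widetilde h(\mu)=\log\lambda$ and $Y_n=g-g\circ S^n\ge-g\circ S^n$. In particular there is $A$ such that, almost surely, the set $\mathcal N=\{n:Y_n\ge-A\}$ has lower density at least $1/2$.

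From now on $x_0$ is a fixed typical point. By (\ref{eq:sections}),
$$\int N_n\,d\sigma=\sum_{|w|=n}\ell_w\ge\E\Big[\frac{\ell_{w_n}}{\Prob(w_n)};\Omega\Big]\ge ce^{-A}\lambda^n\,\Prob(\Omega\cap\{n\in\mathcal N\}).$$
The last probability exceeds $\Prob(\Omega)/3$ for infinitely many $n$. Now (1) follows from Lemma \ref{lem:count}.

On $\Omega$ we have $M_\infty\ge ce^{-A}>0$. Shrinking $\Omega$, we may assume that $(M_n)_n$ is uniformly bounded on it. Then there is an integer $A'$ such that $\Psi_{w_n}\le A'\ell_{w_n}$ on $\Omega$, for all $n\in\mathcal N$. Fix $l\ge1$. For a word $w$ of length $l$, put
$$p_n(w)=\frac{\Prob(w_nw)}{\Prob(w_n)},\qquad p_n'(w)=\frac{\Psi_{w_nw}}{\lambda^l\Psi_{w_n}}.$$
Then $\sum p_n=1$ and $\sum p_n'\le1$. Moreover, $\sum\min\{p_n,p_n'\}$ is the conditional expectation of $\min\{1,M_{n+l}/M_n\}$ given $w_n$. By the dominated convergence theorem for conditional expectations, it tends to one almost surely on $\{M_\infty>0\}$. Therefore $\sum|p_n-p_n'|\to0$ on $\Omega$.

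Take one of the sets $V^*$ fixed for this $l$. Suppose that $V^*$ separates the points of $f^{-l}(x_n)$ and that $\gamma_n(I)$ misses $f^l(V^*)$. Then lifts of $\gamma_n(I)$ by $f^l$ which start at distinct points are disjoint. So, by (\ref{eq:sections}), for each $y\in f^{-l}(x_n)$ the sum of $\ell_{w_nw}$ over the words with $\gamma_{w_nw}(x_0)=y$ is at least $\ell_{w_n}$. The sum of $p_n(w)$ over the same words is $q_l(x_n,y)$. Hence, if $n\in\mathcal N$ is large,
$$q_l(x_n,y)\ge\frac{\lambda^{-l}}{2A'}\quad\text{for all }y\in f^{-l}(x_n).$$
By Lemma \ref{lem:shadow}(2), the two suppositions fail only for a set of $n$ of upper density at most $1/i$, and $i$ is arbitrary. By the ergodic theorem, for each $l_0$ the set of points which satisfy this inequality for all $l\le l_0$ has measure at least $1/2$. Let $E$ be the intersection of these sets.
\end{proof}

The uniqueness in the next statement is proved in the spirit of Bowen \cite{bo}.

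\begin{corollary}\label{cor:hyp}
Every $\mu\in\M(f)$ with $\mu(\HH)=1$ satisfies $\widetilde h(\mu)\le\htop(f)$. Equality holds for at most one such measure. If it exists, it is ergodic, has maximal entropy, and has support $J$.
\end{corollary}
\begin{proof}
By the ergodic decomposition it suffices to consider ergodic measures, and the inequality is part of Proposition \ref{prop:gibbs}. Suppose that equality holds. Let $x\in E$, and let $n$ be as in Proposition \ref{prop:gibbs}(1). At least half of the points $y\in f^{-n}(x)$ satisfy $q_n(x,y)\le2/(c\lambda^n)$, and together they have probability at least $c^2/2$. Since $-\frac1n\log q_n(x_0,x_n)\to h(\mu)$ almost surely, we get $h(\mu)\ge\log\lambda$.

Let $U$ be a connected open set which meets $J$, and let $B$ be a component of $f^{-n}(U)$. By (C), every point of $E$ has a preimage of order $n+j$ in $B$, for some $j\le n_0$. Since $\mu(B)=\int q_{n+j}(x,B)\,d\mu(x)$ for each $j$, we obtain $\mu(B)\ge c_U\lambda^{-n}$. In particular, the support of $\mu$ is $J$.

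Let $\mu'$ be another ergodic measure for which equality holds. By Lemma \ref{lem:count}, for infinitely many $n$ there are $c\lambda^n$ disjoint connected sets, each of measure at least $c\lambda^{-n}$ for both $\mu$ and $\mu'$. Given a finite set $V$, all but $\#V$ of them lie in single elements of $\cP(V)$. Letting $n\to\infty$, we find
$$\sum_{B\in\cP(V)}\min\{\mu(B),\mu'(B)\}\ge c^2,$$
with $c$ independent of $V$. Two disjoint compact sets are always separated by a finite set, so $\mu$ and $\mu'$ are not mutually singular. Hence $\mu=\mu'$.
\end{proof}

\section{Existence and uniqueness of the measure of maximal entropy}\label{sec:mme}
We now have at most one candidate on $\HH$ and one on $\PK$. We first show that they cannot both have maximal entropy. The reason is that the depth would behave like a random walk without drift, whose return time has infinite mean.

\subsection{Excursions to infinity}
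Let $C_1=2C_0/\prod_a|\deg_f(a)|$, where $a$ runs over the critical points in $J_K$ and $|\cdot|$ is the absolute value of $K$. We say that $y$ is \emph{far from $\Sigma$} if $|y-a|>C_1r(y)$ for all $a\in\Sigma$.

\begin{lemma}\label{lem:univ}
There is $\eta\in(0,1)$ such that the following holds for all large $T$. Let $y_0,\dots,y_n$ be a backward orbit in $\T\cap\HH$ with $y_0$ far from $\Sigma$, and put $\tau_j=\tau(y_0)+S_j\varphi(y_j)$. Suppose that $\tau_{j-1}>T$ and $\varphi(y_j)>-\eta\tau_{j-1}$ for $1\le j\le n$. Then $\deg_f(y_j)=1$ and $\tau(y_j)=\tau_j$ for $1\le j\le n$.
\end{lemma}
\begin{proof}
By induction we may assume the conclusion for $j<n$. Since $|f'|\ge cr^{d-1}$ on $\T$, we have $t(y_j)\ge\tau_{j-1}/d-C$ for $1\le j\le n$. In particular all the radii $r(y_j)$ are small. Choose $\eta<n_a/d$ for every $a\in J_K$ with $n_a>0$. For such a point $a$ and large $T$, the hypothesis on $\varphi(y_j)$ rules out $|y_j-a|\le C_1r(y_j)$.

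By Lemma \ref{lem:radii}(2) and (\ref{eq:cocycle}), it suffices to show that $|y_n-a_0|>2C_0r(y_n)$ for every critical point $a_0\in J_K$. Suppose that this fails. Let $a\in J_K$ be a critical point or a point of $\Sigma$. For $y$ near $a$, the inequality $r(f(y))\ge|f'|(y)r(y)$ gives
$$\frac{|f(y)-f(a)|}{r(f(y))}\le\frac1{|\deg_f(a)|}\cdot\frac{|y-a|}{r(y)}.$$
Moreover, if $n_a=0$, then $\iota(f(a))=\deg_f(a)\iota(a)>1$, so $f(a)\in\Sigma$. The orbit of $a_0$ visits each critical point at most once. It follows by induction on $i\in\{1,\dots,n\}$ that $f^i(a_0)\in\Sigma$ and $|y_{n-i}-f^i(a_0)|\le C_1r(y_{n-i})$. For $i=n$ this contradicts the hypothesis on $y_0$.
\end{proof}

\begin{proposition}\label{prop:null}
If $h_\infty(f)=\htop(f)$, then no measure of maximal entropy is carried by $\HH$.
\end{proposition}
\begin{proof}
If $\chi(\rho)\ge0$, then $\htop(f)=\log d$, and the claim follows from Corollary \ref{cor:hbar} because $\rho(J_K)=1$. So assume that $\chi(\rho)<0$. Let $s$ be as in Proposition \ref{prop:nuinf}, so that $e^{P(s)}=\lambda$.

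Let $T$ be large. Run the chain $(y_n)_n$ with kernel $\pi_s$ from any point, and put $\tau_n=\tau_0+S_n\varphi(y_n)$, where $\tau_0>T$ is any number. Let $N$ be the first $n\ge1$ for which $\tau_n\le T$ or $\varphi(y_n)\le-\eta\tau_{n-1}$. If the second inequality holds at time $N$, we say that the chain is killed. The constants below do not depend on $T$, $y_0$ or $\tau_0$.

\medskip
{\bf Step 1} (killing is unlikely): Let $\delta=s\eta/2$ and $Z_n=e^{-\delta\tau_n}(g_{s-\delta}/g_s)(y_n)$. The conditional expectation of $Z_{n+1}$ is $\theta Z_n$, where $\theta=e^{P(s-\delta)-P(s)}$. We have $\theta>1$, because $s$ is the least minimizer of $P$. Separating the last steps with $\varphi\le-R$ from the others, we get
$$(\theta-1)\,\E\sum_{n<N\wedge m}Z_n\le\E Z_{N\wedge m}\le Ce^{-\delta(T-R)}+Ce^{-(s-\delta)R}\,\E\sum_{n<N\wedge m}Z_n.$$
For a fixed large $R$, this yields
\begin{equation}\label{eq:green}
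\E\sum_{n<N}e^{-\delta\tau_n}\le Ce^{-\delta T}\quad\text{and}\quad\sup_m\E\,e^{-\delta\tau_{N\wedge m}}<\infty.
\end{equation}
The conditional probability of being killed at time $n+1$ is at most $Ce^{-2\delta\tau_n}$. Hence, for large $T$,
\begin{equation}\label{eq:kill}
\E[1+\tau_N^+;\text{ killed}]\le C\,\E\sum_{n<N}(1+\tau_n)e^{-2\delta\tau_n}\le\frac12.
\end{equation}

{\bf Step 2} (excursions have infinite mean): By (\ref{eq:mart}), $\tau_n+\kappa(y_n)$ is a martingale. By the second bound in (\ref{eq:green}), when stopped at $N$ it is bounded in $L^1$, so it converges. By the first bound, $\tau_n\to\infty$ on $\{N=\infty\}$. Thus $N<\infty$ almost surely.

Suppose that $\tau_0>T+1+2\|\kappa\|_\infty$. The increments of the martingale have bounded conditional first moments. If $\E N$ were finite, optional stopping and (\ref{eq:kill}) would give $\tau_0\le T+1+2\|\kappa\|_\infty$. So $\E N=\infty$. By the Markov property and (\ref{eq:kill}),
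\begin{equation}\label{eq:infinite}
\E[N;\text{ not killed}]=\sum_{n\ge0}\Prob(N>n,\text{ not killed})\ge\frac12\E N=\infty.
\end{equation}

{\bf Step 3} (conclusion): Suppose that $\mu$ has maximal entropy and $\mu(\HH)=1$. By Corollary \ref{cor:hyp} it is ergodic, so Proposition \ref{prop:gibbs} applies. Take $T$ so large that $B=\{\tau\le T\}$ has positive measure.

By (C), every $x\in E$ has a preimage $y_0$, of some order $l$, as close as we like to a given point of $J_K\setminus\Sigma$. We can thus assume that $y_0$ is far from $\Sigma$ and that $\tau_0=\tau(y_0)$ is as in Step 2. By Lemma \ref{lem:univ}, a path from $y_0$ which is not killed is unramified and first enters $B$ at time $N$. Its probability for $\pi_s$ is
$$\lambda^{-N}e^{s(\tau_N-\tau_0)}g_s(y_N)/g_s(y_0)\le C\lambda^{-N}.$$
Its probability for the backward chain of $\mu$ is at least $q_{l+N}(x,y_N)\ge c\lambda^{-l-N}$. By (\ref{eq:infinite}), the backward chain of $\mu$ started at $y_0$ needs infinite mean time to enter $B$. Since $q_l(x,y_0)>0$, the set of points outside $B$ with this property has positive measure.

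On the other hand, by Kac's formula the mean return time to $B$ is finite from almost every point of $B$. Almost every $y\notin B$ has a first forward iterate $f^j(y)$ in $B$ which is such a point, and $q_j(f^j(y),y)>0$. So the mean entrance time from $y$ is finite, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and Theorem \ref{thm:gap}}
By the variational principle, there are sequences $(\mu_n)_n$ in $\M(f)$ with $h(\mu_n)\to\htop(f)$. Take any such sequence, and a subsequence as in Theorem \ref{thm:usc}. By (\ref{eq:usc}),
$$\htop(f)\le\alpha\,\widetilde h(\mu)+(1-\alpha)\overline h(\nu).$$
Here $\widetilde h(\mu)\le\htop(f)$ by Corollary \ref{cor:hyp}, and $\overline h(\nu)\le h_\infty(f)\le\htop(f)$ by (\ref{eq:usc2}).

If $h_\infty(f)<\htop(f)$, then $\alpha=1$ and $\widetilde h(\mu)=\htop(f)$. So $\mu$ is the measure described in Corollary \ref{cor:hyp}. If $h_\infty(f)=\htop(f)$, then Proposition \ref{prop:null} and Corollary \ref{cor:hyp} force $\alpha=0$, and (\ref{eq:usc2}) gives $\nu=\nu_\infty$.

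In both cases the limit is a measure $\mu_{max}$ of maximal entropy, with support $J$, which does not depend on the sequence or on the subsequence. Thus every maximizing sequence converges to $\mu_{max}$. Applying this to constant sequences and using Remark \ref{rem:fatou}, we conclude that $\mu_{max}$ is the only measure of maximal entropy.\qed

\begin{example}\label{ex}
Let $K=\mathbb C_p$. Let $g$ be a polynomial of degree $m\ge p$ with integral coefficients, such that $g(1)=1$ and the reduction of $g$ has $m$ distinct roots. For $1<|b|<|a|\le|p|^{-1/2}$, consider
$$f(z)=g(z)^p\big(a(z-1)^p+b(z-1)+1\big).$$
The Julia set lies in the residue classes of $1$ and of the roots of $g$. Each point of the closed unit disc has $p$ preimages, counted with multiplicity, in each of these $m+1$ classes. So $\htop(f)\ge\log(m+1)$ by Theorem \ref{thm:formulas}(2).

On the unit disc $|f'-bg^p|\le1/|a|$. Hence $|f'|=|b|$ on the class of $1$, and $|f'|\le|b|/|a|$ on the rest of $J$. In particular the fixed point $1$ is repelling, so (H) holds. Since $\chi(\nu_\infty)\ge0$, the measure $\nu_\infty$ gives mass at most $\log|b|/\log|a|$ to the complement of the class of $1$. By Theorem \ref{thm:formulas}(1), $h_\infty(f)\le\log p+o(1)$ as $|b|\to1$ with $a$ fixed. Therefore, for $|b|$ close to one, $h_\infty(f)<\htop(f)$ and $\mu_{max}$ is carried by $\HH$. These maps have $\chi(\rho)<0$, by Proposition \ref{prop:nuinf}(1).
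\end{example}

\end{document}
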